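# Tangent maps of different types at one singularity of an energy minimizing map

Claude

*Autonomous unpublished manuscript*

**Abstract.** The tangent maps at an isolated singularity of an energy minimizing map need not have the same symmetries. One can be smooth away from the origin while others are cylindrical, or all can be cylindrical with no common axis. More generally, every compact connected family of linear projective maps is the full set of tangent maps of some stationary harmonic map.

---

Let $B$ be the unit ball of $\mathbf R^m$ and let $N$ be a smooth closed Riemannian manifold. A map $u\in W^{1,2}(B,N)$ is *energy minimizing* if it minimizes
$$E(u)=\int_B|Du|^2$$
among maps with its boundary values. It is *stationary harmonic* if it is critical for $E$ under compactly supported variations in both the target and the domain. In either case the rescalings $z\mapsto u(x+rz)$ have weak subsequential limits as $r\to0$, and these are homogeneous of degree zero [SU, L]. They are the *tangent maps* of $u$ at $x$. The *spine* of a tangent map $\varphi$ is the linear space of vectors $v$ such that $\varphi(\cdot+v)=\varphi$.

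The theory of the singular set sorts points by their spines. The stratum $\mathcal S^j$ consists of the points at which no tangent map has a spine of dimension greater than $j$. The definition refers to all the tangent maps at a point because there can be more than one. White [W] constructed a harmonic map with a circle of tangent maps and announced minimizing examples, and Hirsch [H] gave a complete construction of minimizing examples in high dimensions. In these examples, however, every tangent map is smooth away from the origin and has spine $\{0\}$. In White's explicit construction they differ only by a constant in a circle factor of the target.

This leaves open whether a singularity at least has a well-defined type. Must the tangent maps at a point have the same spine? Must they agree up to isometries of the domain and target, or at least have spines of the same dimension?

Two theorems point toward positive answers. Simon [S1] proved that if $N$ is analytic and one tangent map of a minimizer is smooth away from the origin, then there is no other tangent map at that point. For arbitrary smooth $N$, Naber and Valtorta [NV] proved that at $\mathcal H^j$-almost every point of $\mathcal S^j$ a single $j$-plane is the spine of every tangent map. On the other hand, Colding and Naber [CN] showed that tangent cones at one point of a Ricci limit space can split off Euclidean factors of different dimensions. Their spaces are constrained only by a differential inequality.

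We show that all three questions have negative answers for energy minimizing maps.

**Theorem 1.** *Let $n\ge10$ and $m=2n+2$, and identify $\mathbf R^m$ with $\mathbf C^{n+1}$. Each of the following occurs for some $C^\infty$ metric on $N=S^1\times\mathbf{CP}^n$ and some energy minimizing map $u\colon B\to N$ that is smooth except at $0$.*

1. *The spines of the tangent maps at $0$ are exactly the complex subspaces of complex dimensions $0,1,\dots,n-9$.*
2. *For a given $\ell$ with $1\le\ell\le n-9$, the spines of the tangent maps at $0$ are exactly the complex subspaces of complex dimension $\ell$.*

*In both cases the singular set of each tangent map is its spine.*

In (1), some tangent maps have an isolated singularity and others do not. In (2), every tangent map is cylindrical, but no nonzero translation preserves them all. Thus "almost every" cannot be removed from the theorem of Naber and Valtorta, even at points where every spine has dimension exactly $j$.

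In fact we can prescribe the whole set of tangent maps. Let $\Sigma=\mathbf{CP}^n$, with the Fubini–Study metric $g$ for which the Hopf map from the unit sphere is a Riemannian submersion. Let $N=(\mathbf R/2\pi\mathbf Z)\times\Sigma$, with product metric $h_0=dy^2+g$. Let $\mathcal P$ be the projective space of nonzero complex $(n+1)\times(n+1)$ matrices modulo scalars. Each $A\in\mathcal P$ defines a homogeneous map
$$\varphi_A(x)=(0,[Ax])\in N,\qquad x\in\mathbf C^{n+1}\setminus\ker A .$$
Write $\|A\|_{\rm op}$ for the operator norm of a matrix $A$.

**Theorem 2.** *Let $n\ge2$ and $m=2n+2$, and let $K\subset\mathcal P$ be nonempty, compact and connected. Every $C^\infty$ neighborhood of $h_0$ contains a metric $h$ for which there is a stationary harmonic map $u\colon B\to(N,h)$, smooth except at $0$, whose set of tangent maps at $0$ is exactly $\{\varphi_A:A\in K\}$. If*
$$\operatorname{tr}A^*A>9\|A\|_{\rm op}^2\quad\text{for every }A\in K,\tag{1}$$
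*then $h$ and $u$ can be chosen so that $u$ is the only energy minimizing map with its boundary values.*

The hypotheses on $K$ are natural. The set of tangent maps at a point is always compact and connected in $L^2_{\rm loc}$, since it is the limit set of a precompact curve.

*Proof of Theorem 1.* Suppose $A$ has rank at least $2$. Then $\varphi_A$ is smooth off $\ker A$, invariant under translation by $\ker A$, and discontinuous at $0$. So its spine and its singular set both equal $\ker A$.

For the second assertion, apply Theorem 2 to the Grassmannian of orthogonal projections of rank $n+1-\ell\ge10$. For the first, apply it to
$$K=\{A:\operatorname{tr}A^*A\ge10\|A\|_{\rm op}^2\}.$$
This compact set is connected, since increasing all singular values to the largest one deforms any element, within $K$, into the projective unitary group. Every element has rank at least $10$, and every orthogonal projection of rank at least $10$ belongs to $K$. ∎

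*Proof of Theorem 2.* Let $G=PGL(n+1,\mathbf C)\subset\mathcal P$, regarded as the group of holomorphic automorphisms of $\Sigma$, and let $H=PU(n+1)$. Our map will be
$$u(x)=\bigl(y(t),\,A_{y(t)}[x]\bigr),\qquad t=-\log|x|,\tag{2}$$
where $y(t)$ decreases to $0$ and $A_y$ is a path in $G$ that accumulates on $K$ as $y\to0$.

The device of driving a slow motion in $\log|x|$ by a target perturbation that vanishes to infinite order at $y=0$ is due to White [W]. Prescribing blow-ups by slowly traversing a path of cross sections is the method of [CN]. As in Simon's construction of singular minimal hypersurfaces [S2], we choose the solution first and then solve for the metric. Here that is a linear problem, and it has one obstruction, which we deal with first.

Holomorphic maps between Kähler manifolds are harmonic [ES], so each $A\in G$ is a harmonic diffeomorphism of $\Sigma$. If $\omega$ is the Kähler form, then $|dA|^2\,d\mathrm{vol}=2A^*\omega\wedge\omega^{n-1}/(n-1)!$. Since $A$ is homotopic to the identity,
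$$\int_\Sigma|dA|^2=2n\operatorname{vol}(\Sigma).\tag{3}$$

A tangent vector to $G$ at $A$ is a vector field along the map $A$. Give $G$ the $L^2$ metric $\langle V,V'\rangle=\int_\Sigma g(V,V')$. This metric is real analytic and invariant under left and right translation by $H$.

The Killing fields of $\Sigma$ are the elements $X$ of the Lie algebra $\mathfrak h$ of $H$. Each gives two tangent vectors at $A$, namely $XA=X\circ A$ and $AX=dA(X)$. Call a vector at $A$ *horizontal* if it is orthogonal to every $AX$. Thus a path $A_y$ is horizontal if and only if
$$\int_\Sigma g\bigl(\partial_yA_y,\,dA_y(X)\bigr)=0\quad\text{for all }X\in\mathfrak h\text{ and all }y.\tag{4}$$
The horizontal spaces form a principal connection on $G\to G/H$. They are also invariant under left translation by $H$.

**Lemma 1.** *If $W\subset\mathcal P$ is an open neighborhood of $K$, there is a smooth horizontal path $A_y\in G\cap W$, $0<y<\infty$, whose set of limit points as $y\to0$ is $K$.*

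*Proof.* Let $Z$ be the set of points of $G$ that can be joined to the identity by a piecewise smooth horizontal path. We claim that $Z=G$.

Since paths in $G/H$ have horizontal lifts, $Z$ meets every coset $AH$. By invariance, $Z$ is preserved under conjugation by $H$, and $Z\cap H$ is a normal subgroup of $H$. Moreover, if $A\in Z$ and $a\in H$, then $Aa\in Z$ if and only if $a\in Z\cap H$. The group $H$ is simple as an abstract group. So if the claim is false, then $Z\cap H$ is trivial and $Z$ meets every coset exactly once.

Assume this, and let $A\in Z$ and $X\in\mathfrak h$. Choose $X'\in\mathfrak h$ so that $XA-AX'$ is horizontal. The path $e^{sX}Ae^{-sX'}$ is then horizontal, so it lies in $Z$. The point $e^{sX}Ae^{-sX}$ lies in $Z$ and in the same coset. Hence $X'=X$. Thus $XA-AX$ is orthogonal to $AX$, and
$$\|XA-AX\|^2=\|XA\|^2-\|AX\|^2.\tag{5}$$

Let $\{X_i\}$ be an orthonormal basis of $\mathfrak h$ for an invariant inner product. The tensor $\sum X_i\otimes X_i$ on $\Sigma$ is $H$-invariant. The isotropy representation is irreducible, so after scaling we may assume that this tensor is $g^{-1}$. Then
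$$\sum\|X_iA\|^2=2n\operatorname{vol}(\Sigma),\qquad \sum\|AX_i\|^2=\int_\Sigma|dA|^2 .$$
By (3) and (5), $X_iA=AX_i$ for every $i$. Schur's lemma now shows that $A$ is the identity of $G$. This is impossible for all $A\in Z$, since $Z$ meets every coset. The claim follows.

We use two standard results about a distribution spanned by real analytic vector fields [AS, Chapter 5].

* By Nagano's theorem, the points reachable from a given point by horizontal paths form an immersed submanifold whose tangent spaces are spanned by the fields and their iterated brackets.
* By the Chow–Rashevskii theorem, if these span the tangent space everywhere, then any two points of a connected open set are joined, within that set, by a piecewise smooth horizontal path.

Our distribution is spanned by the horizontal projections of the left invariant fields, which are analytic. Since $Z=G$, the conclusion of the Chow–Rashevskii theorem holds in $G$. After reparametrization, the paths may be taken smooth and constant near their ends.

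Let $W_j$ be the open $\delta_j$-neighborhood of $K$ in $\mathcal P$, where $\delta_j\downarrow0$ and $W_1\subset W$. Each $W_j$ is connected. Since $\mathcal P\setminus G$ is a complex hypersurface, $W_j\cap G$ is connected and dense in $W_j$.

We can therefore choose successive horizontal paths, each starting where the previous one ends, so that the $j$th lies in $W_j\cap G$, passes within $\delta_j$ of every point of $K$, and ends in $W_{j+1}\cap G$. Traverse the $j$th path as $y$ decreases from $2^{1-j}$ to $2^{-j}$, and let $A_y$ be constant for $y\ge1$. ∎

**Lemma 2.** *Let $A_y$, $0<y<\infty$, be a smooth horizontal path in $G$, let $\mu$ be a positive continuous function on $(0,\infty)$, and let $\mathcal U$ be a $C^\infty$ neighborhood of $h_0$. There are a metric $h\in\mathcal U$ and a smooth function $y\colon[0,\infty)\to(0,1]$, decreasing to $0$, such that*
$$|\dot y|+|\ddot y|\le\mu(y)\tag{6}$$
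*and such that the map (2) is harmonic from $B\setminus\{0\}$ to $(N,h)$.*

*Proof.* We will take $y(0)=1$ and $\dot y=-\varepsilon(y)$, where $\varepsilon$ is smooth and $0<\varepsilon(y)\le y$ on $(0,2)$. Then $y(t)$ exists for all $t\ge0$ and decreases to $0$. The map
$$U(t,p)=(y(t),A_{y(t)}(p))$$
is a diffeomorphism of $(0,\infty)\times\Sigma$ onto $(0,1)\times\Sigma\subset N$.

On functions of $(t,[x])$, the Euclidean Laplacian is $e^{2t}(\partial_t^2-2n\partial_t+\Delta_\Sigma)$. Inner products of gradients are $e^{2t}$ times those of the metric $dt^2+g$. Thus $u$ is harmonic if and only if $U$ is critical for
$$\iint\bigl(|\partial_tU|_h^2+|d_\Sigma U|_h^2\bigr)e^{-2nt}\,d\mathrm{vol}\,dt .$$
Because $U$ is a diffeomorphism, every compactly supported variation field has the form $dU(Y)$. So $U$ is critical if and only if $\iint\operatorname{tr}(\mathcal L_YU^*h)\,e^{-2nt}=0$ for all compactly supported $Y$. This is the conservation law for the stress-energy tensor [BE].

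Write
$$U^*h=\alpha\,dt^2+dt\otimes\beta+\beta\otimes dt+\sigma,$$
where $\alpha$, $\beta$ and $\sigma$ are a function, a $1$-form and a symmetric $2$-tensor on $\Sigma$, depending on $t$. For the rest of this proof, $d$, $\operatorname{div}$ and $\operatorname{tr}$ refer to $(\Sigma,g)$.

For $Y=\zeta\partial_t$, the integrand, apart from the weight $e^{-2nt}$, is
$$\zeta\,\partial_t(\alpha+\operatorname{tr}\sigma)+2\alpha\,\partial_t\zeta+2\langle\beta,d\zeta\rangle .$$
For $Y$ tangent to $\Sigma$, it is
$$Y(\alpha+\operatorname{tr}\sigma)+2\beta(\partial_tY)+2\langle\sigma,\nabla Y\rangle .$$
Integrating by parts, we find that $u$ is harmonic if and only if
$$\begin{aligned}
\partial_t(\operatorname{tr}\sigma-\alpha)+4n\alpha-2\operatorname{div}\beta&=0,\\
d(\alpha+\operatorname{tr}\sigma)-2\partial_t\beta+4n\beta-2\operatorname{div}\sigma&=0.
\end{aligned}\tag{7}$$

Set
$$q=1+|\partial_yA_y|^2,\qquad\theta=g(\partial_yA_y,dA_y(\cdot)),\qquad\sigma_0=A_y^*g .$$
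These do not depend on $\varepsilon$. Since each $A_y$ is harmonic,
$$2\operatorname{div}\sigma_0=d\operatorname{tr}\sigma_0,\qquad2\operatorname{div}\theta=\partial_y\operatorname{tr}\sigma_0.\tag{8}$$

Let $\Psi(y,p)=(y,A_y(p))$. On $(0,2)\times\Sigma$ we look for $h$ in the form $h_0+\Psi_*k$. Here $k$ is a $y$-dependent symmetric $2$-tensor on $\Sigma$, regarded as a tensor on the product that annihilates $\partial_y$. Then
$$\alpha=\varepsilon^2q,\qquad\beta=-\varepsilon\theta,\qquad\sigma=\sigma_0+k .$$
Write $k=\frac{T}{2n}g+k^\circ$ with $k^\circ$ trace-free. By (8) and the relation $\partial_t=-\varepsilon\partial_y$, the system (7) becomes
$$\begin{aligned}
\partial_y(T-\varepsilon^2q)&=4n\varepsilon q,\\
2\operatorname{div}k^\circ&=\Bigl(1-\frac1n\Bigr)dT+d(\varepsilon^2q)-2\varepsilon\,\partial_y(\varepsilon\theta)-4n\varepsilon\theta .
\end{aligned}\tag{9}$$

We solve the second equation by York's method [Y]. The operator
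$$X\mapsto\operatorname{div}\bigl(\text{trace-free part of }\mathcal L_Xg\bigr)$$
is elliptic and self-adjoint, and its kernel consists of the conformal vector fields. A closed Einstein manifold of dimension greater than $2$ with a conformal field that is not Killing is a round sphere [YN]. Since $n\ge2$, the kernel is therefore $\mathfrak h$.

It follows that there is a continuous linear operator $R$, from smooth $1$-forms $\rho$ with $\int_\Sigma\rho(X)=0$ for all $X\in\mathfrak h$ to smooth trace-free symmetric tensors, such that $2\operatorname{div}R\rho=\rho$. Exact forms lie in the domain of $R$, because Killing fields are divergence-free. By (4), so do $\theta$ and $\partial_y\theta$. Thus, subject to convergence, (9) is solved by
$$T=\varepsilon^2q+4n\int_0^y\varepsilon q\,dy',\qquad k^\circ=R\rho,\tag{10}$$
where $\rho$ is the right side of the second equation in (9).

It remains to choose $\varepsilon$ so that $h$ extends smoothly across $y=0$. For $j\ge0$, let $\chi_j\ge0$ be smooth and positive exactly on $(2^{-j-1},2^{-j+1})$. Put
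$$\varepsilon=\sum_{j\ge0}c_j\chi_j,\qquad0<c_j\le1 .$$
Each term in (10) is linear or quadratic in $\varepsilon$, and the quadratic terms are local in $y$. Expanding gives
$$k=\sum_{j\ge0}c_j\bigl(k_j+c_jk_j'+c_{j-1}k_j''\bigr),\qquad c_{-1}=0.\tag{11}$$
The tensors $k_j,k_j',k_j''$ are smooth on $(0,\infty)\times\Sigma$, do not depend on the constants $c_i$, and vanish for $y\le2^{-j-1}$.

Fix a cutoff $\eta(y)$ equal to $1$ for $y\le2$ and to $0$ for $y\ge3$. Then $\eta\Psi_*k_j$, $\eta\Psi_*k_j'$ and $\eta\Psi_*k_j''$ extend by zero to smooth tensors on $N$. Given an integer $s\ge0$ and $\delta>0$, choose $c_j$ so that $c_j$ times the sum of their $C^{j+s}(N)$ norms is at most $\delta2^{-j}$. The series for
$$h=h_0+\eta\Psi_*k$$
then converges in $C^\infty(N)$. For $s$ large and $\delta$ small, $h$ is a metric in $\mathcal U$. The series (11) converges smoothly on compact subsets of $(0,2)\times\Sigma$, so (9) holds there.

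Finally, $|\dot y|+|\ddot y|=\varepsilon(1+|\varepsilon'|)$, and $|\varepsilon'|\le\sum|\chi_j'|$ is locally bounded independently of the $c_j$. So (6) and the condition $\varepsilon\le y$ hold once each $c_j$ is small enough. ∎

We now prove the first assertion of Theorem 2. Take the path from Lemma 1. Apply Lemma 2 with $\mu$ so small that $|\partial_tU|_{h_0}\le1$ and that the speed of $t\mapsto A_{y(t)}$ in $\mathcal P$ is at most $y(t)$. By (3),
$$\int_{B_r}|Du|^2\le Cr^{m-2}\qquad(0<r\le1).\tag{12}$$
In particular $u\in W^{1,2}(B,N)$.

Cutting off a variation in $B_r$ changes the first variation of energy by $O(r^{m-2})$ for target variations and by $O(r^{m-3})$ for domain variations. Since $u$ is smooth and harmonic away from $0$, it is stationary harmonic in $B$. It is discontinuous at $0$, because its second component maps every sphere about $0$ onto $\Sigma$.

Let $r_i=e^{-t_i}\to0$. After passing to a subsequence, $A_{y(t_i)}$ converges to some $A\in K$, and every $A\in K$ arises in this way. The speed of the path tends to $0$, so $A_{y(t_i-\log|x|)}\to A$ for each $x\ne0$. Hence
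$$u(r_ix)\to\varphi_A(x)\qquad\text{for }x\notin\ker A .$$
By (12), the convergence is also weak in $W^{1,2}_{\rm loc}$. Thus the tangent maps are exactly the $\varphi_A$ with $A\in K$.

Now assume (1). We prove minimality by comparing the second fundamental form of the target with a Hardy inequality, as Jäger and Kaul [JK] did for the equator map. The weight must follow the moving matrix $A_y$, because the kernels of its limits vary.

Choose $\Lambda>9$ so that $K$ lies in the open set
$$W=\{A:\operatorname{tr}A^*A>\Lambda\|A\|_{\rm op}^2\},$$
use this $W$ in Lemma 1, and set
$$\lambda=\frac{8(\Lambda-5)}{\Lambda-1}>4 .$$
From now on, $|Du|$ is measured with $h_0$.

**Lemma 3.** *If $\mu$ is small enough, then*
$$\int_B|Dw|^2\ge\lambda\int_B|Du|^2|w|^2\quad\text{for all }w\in W^{1,2}_0(B).\tag{13}$$

*Proof.* For a fixed invertible matrix $A$ representing a point of $W$, put
$$a=\operatorname{tr}A^*A,\qquad b=\frac{|A^*Ax|^2}{|Ax|^2},\qquad f=|Ax|^{-8}.$$
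We have $\Delta|Ax|^2=4a$ and $\bigl|D|Ax|^2\bigr|^2=4b|Ax|^2$. Also
$$|d\varphi_A(\xi)|^2=\frac{|A\xi|^2}{|Ax|^2}-\frac{|\langle A\xi,Ax\rangle|^2}{|Ax|^4},$$
where the inner product is Hermitian. Therefore
$$-\frac{\Delta f}{f}=\frac{16(a-5b)}{|Ax|^2},\qquad|D\varphi_A|^2=\frac{2(a-b)}{|Ax|^2}.$$
Since $b\le\|A\|_{\rm op}^2<a/\Lambda$,
$$-\Delta f/f>\lambda|D\varphi_A|^2\qquad(x\ne0).\tag{14}$$

Lift $A_y$ to a smooth path of matrices and let $F(x)=|A_{y(t)}x|^{-8}$. The quantity
$$|x|^2\bigl(-\Delta F/F-\lambda|Du|^2\bigr)$$
is a continuous function of $(y,\dot y,\ddot y,x/|x|)$, determined by the path alone. By (14), it is positive when $\dot y=\ddot y=0$. The unit sphere is compact, so it remains positive under (6) for a suitable positive continuous $\mu$.

For $w\in C_c^\infty(B\setminus\{0\})$, integration by parts gives
$$\int|Dw|^2+\frac{\Delta F}{F}|w|^2=\int F^2|D(w/F)|^2\ge0,$$
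which proves (13) for such $w$. These functions are dense in $W_0^{1,2}(B)$, so Fatou's lemma gives the general case. ∎

Embed $(N,h_0)$ isometrically in a Euclidean space $\mathbf R^L$ by
$$(y,[z])\mapsto\bigl(e^{iy},\,zz^*/\sqrt2\bigr),\qquad|z|=1,$$
where Hermitian matrices carry the Hilbert–Schmidt norm. Its second fundamental form satisfies
$$\langle\mathrm{II}_p(\xi,\xi),\,p'-p\rangle\le2|\xi|^2|p'-p|^2\qquad(p,p'\in N,\ \xi\in T_pN).\tag{15}$$

It suffices to check this on each factor. On the circle it holds with $\frac12$ in place of $2$. On $\Sigma$, a unit speed geodesic is $[z\cos s+e\sin s]$, with $z,e$ Hermitian orthonormal. Its acceleration at $s=0$ is $\sqrt2(ee^*-zz^*)$. If $p'=[z']$ with $|z'|=1$, then $|p'-p|^2=1-|\langle z',z\rangle|^2$, and the left side of (15) is
$$|\langle z',e\rangle|^2+1-|\langle z',z\rangle|^2\le2|p'-p|^2 .$$

Extend $h-h_0$ to a smooth compactly supported field $M$ of symmetric matrices on $\mathbf R^L$. By shrinking $\mathcal U$, we can arrange $\|M\|_{C^2}\le\delta$ for any prescribed $\delta>0$. Below, $C$ depends only on $n$. The $h$-energy of a map $v$ into $N$ is
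$$E_h(v)=\int_B\mathcal F(v,Dv),\qquad\mathcal F(z,P)=|P|^2+\sum_i\langle M(z)P_i,P_i\rangle .$$

On $B\setminus\{0\}$, the Euler–Lagrange expression of $u$ is
$$\nu=\mathcal F_z(u,Du)-\operatorname{div}\mathcal F_P(u,Du)=-2\Delta u-2M(u)\Delta u+O(\delta|Du|^2).$$
Since $u$ is harmonic for $h$, the vector $\nu$ is normal to $N$. So the tangential part of $\Delta u$ is bounded by $C\delta(|\Delta u|+|Du|^2)$. Its normal part is $\sum_i\mathrm{II}(\partial_iu,\partial_iu)$. For small $\delta$ it follows that $|\Delta u|\le C|Du|^2$ and
$$\nu=-2\sum_i\mathrm{II}(\partial_iu,\partial_iu)+\nu_1,\qquad\nu_1\perp T_uN,\qquad|\nu_1|\le C\delta|Du|^2 .$$

Let $v\in W^{1,2}(B,N)$ have the same boundary values as $u$, and put $w=v-u$. The component of $w$ normal to $N$ at $u$ is at most $C|w|^2$. Hence (15) gives
$$\langle\nu,w\rangle\ge-(4+C\delta)|Du|^2|w|^2.\tag{16}$$
Taylor expansion of $M$ gives
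$$\mathcal F(v,Dv)-\mathcal F(u,Du)\ge\mathcal F_z\cdot w+\mathcal F_P\cdot Dw+(1-C\delta)|Dw|^2-C\delta|Du|^2|w|^2,$$
with the derivatives of $\mathcal F$ evaluated at $(u,Du)$.

The first two terms on the right have integral $\int\langle\nu,w\rangle$. Indeed, $\nu$ and $\mathcal F_z$ are integrable, $\mathcal F_P$ is square integrable, and $w$ is a limit, in $W^{1,2}$ and almost everywhere, of uniformly bounded maps in $C_c^\infty(B\setminus\{0\},\mathbf R^L)$. By (16) and (13),
$$E_h(v)-E_h(u)\ge\Bigl(1-C\delta-\frac{4+C\delta}{\lambda}\Bigr)\int_B|Dw|^2 .$$
Since $\lambda>4$, the coefficient is positive when $\delta$ is small in terms of $n$ and $\lambda$. Both $\mu$ and $\mathcal U$ can be fixed before Lemma 2 is applied, so all the choices are compatible. Thus $u$ is the unique minimizer, and Theorem 2 is proved. ∎

## Remarks

Taking $n=2$ and $K=\mathcal P$ gives a stationary harmonic map from the unit ball of $\mathbf R^6$, with one singular point, whose tangent maps include the cone over the Hopf map, cylinders along every complex line, and constants. The constants come from matrices of rank one. A constant tangent map at a singular point of a stationary map was already known to be possible [HLP]. Here constant and nonconstant tangent maps occur at the same point.

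Condition (4) expresses conservation of angular momentum. If $X$ is a Killing field, the second equation in (7) shows that $J(t)=\int_\Sigma\beta(X)$ satisfies $\dot J=2nJ$. A bounded solution must vanish. So one cannot turn the spine simply by rotating a fixed map in the domain. It turns through the holonomy of repeated changes of shape, as in the familiar problem of the falling cat.

If a minimizer from Theorem 1 is extended to be independent of additional variables, it remains locally minimizing, by Fubini's theorem. Thus in every dimension $m\ge22$ there is a minimizer with a singular set of dimension $m-22$ such that tangent maps with spines of different dimensions occur at every singular point.

## Open questions

**1.** What is the lowest dimension in which tangent maps of a minimizer at one point can have different spines? It is at least $4$, by [SU], and at most $22$. Can it happen with spines of the largest possible dimension, $m-3$? The Hardy inequality used here does not reach that case.

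**2.** Must the spine be unique if the target is analytic? Our metrics agree with the analytic metric $h_0$ to infinite order along $y=0$, but they are not analytic.

**3.** Can the behavior in Theorem 1 persist, for a fixed target, under all small changes of the boundary values?
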